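# Polynomial Maps into Spheres and Classical Groups in a Linear Stable Range

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a compact real algebraic set of dimension $d$ and let $N\ge 1500(d+1)$. We prove that polynomial maps $X\to S^{N-1}$ are dense among continuous maps, that polynomial orthonormal frames of corank $N$ on $X$ have polynomial completions, and that every continuous map from $S^d$ to $SO(N)$ or $SU(N)$ is a uniform limit of polynomial maps. The linear order of this range is optimal.

---

Let $X$ be a compact real algebraic set. A map from $X$ to a subset of a real vector space is called *polynomial* if its coordinates are restrictions of real polynomials; denominators are not allowed. The letter $\mathbb F$ stands for $\mathbb R$ or $\mathbb C$, and $G_N$ for $SO(N)$ or $SU(N)$ accordingly, with the usual inclusions $G_N\subset G_{N+1}$. Our result is the following.

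**Theorem 1.** *Let $d=\dim X$ and $N\ge 1500(d+1)$.*

*(a) Every continuous map $X\to S^{N-1}$ is a uniform limit of polynomial maps $X\to S^{N-1}$.*

*(b) If $v_1,\dots,v_j:X\to\mathbb F^{N+j}$ are polynomial and orthonormal at each point, then they are the first columns of a polynomial map $X\to G_{N+j}$.*

*(c) A continuous map $X\to G_N$ is a uniform limit of polynomial maps $X\to G_N$ if and only if it is homotopic to a polynomial map in $G_{N'}$ for some $N'\ge N$. For $X=S^d$ this always holds.*

Part (a) answers the question of how large a sphere must be for the Weierstrass theorem to hold with values in it. If nowhere vanishing denominators are allowed, $N-1>d$ is enough, by Bochnak and Kucharz [3]. Polynomial maps are much more rigid. Qian and Tang [10] recently proved density for self-maps of even dimensional spheres, but for general $X$ I know of no published bound depending only on $d$. On a torus, (b) is the matrix extension problem of wavelet theory, solved for the circle in [5]. As for (c), Clifford modules give polynomial representatives of the stable groups $\pi_d(O)$ and $\pi_d(U)$ [1], with matrices of size about $2^{d/2}$.

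No part of the theorem holds in a sublinear range. Wood [13] showed that polynomial maps $S^d\to S^{N-1}$ are constant when a power of two lies in $[N,d]$. Hence (a) fails on $S^d$ for $2\le N\le d/2$, and (c) fails for $2\le N\le d/4$. For even $d\ge2$, the inclusion $S^d\subset\mathbb R^{d+1}$ violates (b) with $N=d$. We do not determine the exact thresholds, and the constant 1500 has not been optimized.

To prove (a) we approximate the map from inside the ball and add an orthogonal polynomial vector of exactly the missing length. This requires sums of few squares. The classical bounds of Pfister [8] and Mahé [6] are exponential in $d$, so we first prove linear ones.

An *algebra* will be a finitely generated commutative $\mathbb R$-algebra. Its *real* and *complex points* are its homomorphisms to $\mathbb R$ and $\mathbb C$. An element is *positive* if it is $>0$ at every real point. The dot is the standard bilinear product, and a bar over a polynomial conjugates its coefficients. We use the following known facts.

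* If the set of real points of an algebra is compact, possibly empty, then every positive element is a sum of squares (Schmüdgen [11]).
* If $\psi_1,\psi_2\in\mathbb R[t]$ and $\{\psi_2\ge0\}$ is compact, then every polynomial that is $>0$ on $\{\psi_1\ge0,\psi_2\ge0\}$ equals $\sigma_0+\sigma_1\psi_1+\sigma_2\psi_2$, where the $\sigma_i$ are sums of squares (Putinar [9]). In $\mathbb R[t]$ they are then sums of two squares.
* Over a field of characteristic zero, the form $x_1^2+\dots+x_{2^k}^2$ is hyperbolic as soon as it is isotropic (Pfister, see [4, chapter X]).
* For $\nu=2,4,8$, a sum of $\nu j$ squares times a sum of $\nu$ squares is a sum of $\nu j$ squares.

We begin on the torus $T^n=(S^1)^n$. Let $P_n$ be its ring of polynomial functions, and let $R_n$ be the ring of quotients whose denominator has no zero on $T^n$.

**Lemma 1.** *Let $f\in R_n[t]$ be monic of degree $2m>0$, with no real root at any point of $T^n$. Then $f=g\bar g+\sigma h\bar h$, where $\sigma\in R_n$ is $>0$ on $T^n$ and $g,h\in R_n[i][t]$ have degree at most $m$.*

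**Proof.** For indeterminates $s,t_1,\dots,t_{2m}$ set
$$\Phi=\prod_{\varepsilon\in\{\pm1\}^{2m}}\Big(s+i\sum_j\varepsilon_jt_j\Big),$$
and let $\Psi$ be the product of the factors with $\varepsilon_1=1$. Then $\Phi=\Psi\bar\Psi$, and $\Phi$ is real and symmetric in the $t_j$. As $\Psi$ is symmetric in $t_2,\dots,t_{2m}$, we have $\Psi=\gamma(t_1)$ for a polynomial $\gamma(t)$ whose coefficients are symmetric in all the $t_j$. By symmetry $\gamma\bar\gamma-\Phi$ vanishes at every $t_j$, so it is divisible by $\prod(t-t_j)$. Specialize this product to $f$, and $s$ to an element of $P_n$. We get $\Phi\in R_n$ and $\gamma\in R_n[i][t]$ with $\gamma\bar\gamma\equiv\Phi\pmod f$.

Now let the $t_j$ be the roots of $f$ at a point of $T^n$. The functions $H=\sum|\operatorname{Im}t_j|$ and $\delta=\min|\operatorname{Im}t_j|$ are continuous and $>0$ on $T^n$. Choose $s\in P_n$ with $H-2\delta<s<H$. The factor of $\Phi$ with $\varepsilon_j=\operatorname{sign}\operatorname{Im}t_j$ equals $s-H<0$. The other factors have real part at least $s-H+2\delta>0$ and are permuted by conjugation. Hence $\sigma=-\Phi>0$.

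We look for $g$ monic of degree $m$ and $h$ of degree $<m$ with $g\equiv\gamma h\pmod f$. This is a system of $2m$ linear equations in $2m$ unknowns over $R_n[i]$. The congruence implies that $f$ divides $g\bar g+\sigma h\bar h$.

At a point of $T^n$, a solution of the homogeneous system has $\deg g,\deg h<m$. So $g\bar g+\sigma h\bar h=0$, and evaluating at real $t$ gives $g=h=0$. Thus the determinant has no zero on $T^n$, and the system is solvable over $R_n[i]$. For its solution $g\bar g+\sigma h\bar h$ is monic of degree $2m$, so it equals $f$. $\square$

Denominators will be removed, twice, by the following identity. If $\varepsilon>0$ and $f_1=f-\varepsilon(1+f^2)$, then for any $W$
$$f=Wf_1+\frac\varepsilon2\,W_+\,(1+f)^2+\frac\varepsilon2\,W_-\,(1-f)^2,\qquad W_\pm=W\pm\frac{1-W}{2\varepsilon}.\tag{1}$$

**Lemma 2.** *In $P_n$, and in any quotient of $P_n$, every positive element is a sum of $16n+8$ squares.*

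**Proof.** A positive element of $P_n/(p_1,\dots,p_k)$ has a positive lift: add to any lift a large multiple of $\sum p_j^2$. So it suffices to treat $P_n$. We use induction, the case $n=0$ being clear.

Let $f\in P_n$ be positive and take $\varepsilon$ so small that $f_1$ is positive. Let $\theta$ be the last angle, and let $m>0$ be even and at least the degree of $f_1$ in $\theta$. With $y=\sin(\theta/2)$ and $t=\cot(\theta/2)$ we have $f_1=\lambda y^{2m}\tilde f(t)$. Here $\lambda=f_1|_{\theta=0}$ is positive, and $\tilde f\in R_{n-1}[t]$ is monic of degree $2m$ without real roots.

Since $m$ is even, $y^mg(t)$ is a trigonometric polynomial in $\theta$ whenever $\deg g\le m$. Applying lemma 1 and clearing denominators we obtain
$$D^2f_1=\sigma_1Q_1+\sigma_2Q_2,$$
where $D,\sigma_1,\sigma_2\in P_{n-1}$ are positive and $Q_1,Q_2$ are sums of two squares in $P_n$.

Choose positive $u_1,u_2\in P_{n-1}$ such that $\alpha_j=\sigma_ju_j^2$ is uniformly close to 1 for $j=1,2$. Then choose $u_0\in P_{n-1}$ such that $W=(Du_0u_1u_2)^2$ is uniformly close to 1. Put $\alpha_3=W_+$ and $\alpha_4=W_-$. By (1),
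$$f=\alpha_1Q_1'+\dots+\alpha_4Q_4',$$
each $Q_j'$ being a sum of two squares. If the approximations are good enough, $\tau=1-\sum(\alpha_j-1)^2\in P_{n-1}$ is positive. Moreover
$$2\alpha_j=\tau+\alpha_j^2+\sum_{l\ne j}(\alpha_l-1)^2 .$$
By the four-square identity, $2f$ is therefore $\tau\sum Q_j'$ plus 16 squares. By induction and the eight-square identity, $\tau\sum Q_j'$ is a sum of $16(n-1)+8$ squares. $\square$

From now on put $\kappa=32d+40$ and $r=7\kappa+4$, and let $q$ be the power of two with $\kappa/2<q\le\kappa$.

**Lemma 3.** *Let $A\neq0$ be a reduced algebra of dimension at most $d$ whose set of real points is compact, possibly empty. There is a positive element $E\ne0$ of $A$ such that every positive $f\in A$ is a sum of $\kappa$ squares in $A'=A[1/(E(1+f^2))]$.*

**Proof.** By Schmüdgen's theorem, after scaling a set of generators and enlarging it, $A$ has generators with $x_1^2+\dots+x_n^2=1$. Let $V$ be the closure of the set of complex points in $\mathbb P^n(\mathbb C)$. It lies on the quadric $x_1^2+\dots+x_n^2=x_0^2$, so its real points are those of $A$.

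For a nonreal $p\in V$, the condition $|l(p)|=|l(\bar p)|$ defines a proper real algebraic subset of the space of complex linear forms $l$. Since $V$ has real dimension at most $2d$, a dimension count shows that almost every choice of $l_1,\dots,l_{2d+1}$ has this property:
$$p\in V\text{ and }|l_j(p)|=|l_j(\bar p)|\text{ for all }j\ge1\ \Longrightarrow\ p\text{ is real}.\tag{2}$$
Choose such forms close to $x_0$, and set $x_0=1$. Then $E=\prod l_j\bar l_j\in A$ is positive and nonzero.

Given $f$, put $l_0=1+if$ and $z_j=l_j/\bar l_j\in A'\otimes\mathbb C$ for $0\le j\le 2d+1$. As $z_j\bar z_j=1$, the real and imaginary parts of the $z_j$ generate a subalgebra $B\subset A'$ that is a quotient of $P_{2d+2}$.

The complex points of $A'$ have constructible and Zariski dense image among those of $B$, so this image is dense in the usual topology. Hence any real point of $B$ is the limit of the images of complex points $p_\nu$ of $A'$. We may assume $p_\nu\to p\in V$. Since $|z_j(p_\nu)|\to1$, (2) shows that $p$ is a real point of $A$.

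It follows that $2f/(1+f^2)$, the imaginary part of $z_0$, is a positive element of $B$. By lemma 2 it is a sum of $16(2d+2)+8=\kappa$ squares. Multiply by $(1+f^2)/2$, which is a sum of two squares. $\square$

Taking $f=-1$ in a domain without real points, and using $2q>\kappa$ and Pfister's theorem, we get:

**Corollary 1.** *Let $B$ be an algebra of dimension at most $d$ without real points. Over the residue field of any prime of $B$, the sum of $2q$ squares is hyperbolic.*

The next lemma passes from residue fields to the ring by induction on the dimension, in the spirit of [6] and [7]. It uses the Taylor polynomial $\varphi_M$ of order $M$ of $(1-t)^{-1/2}$, through the congruence $(1-t)\varphi_M^2\equiv1\pmod{t^{M+1}}$, as in Turiel [12].

**Lemma 4.** *Let $B$ be an algebra of dimension at most $d$ without real points. Let $u_1,\dots,u_k\in B^{2q}$, $0\le k\le4$, be linearly independent at every complex point. Then every $f\in B$ equals $w\cdot w$ for some $w\in B^{2q}$ orthogonal to the $u_j$.*

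**Proof.** It is enough to treat $f=\pm1$, allowing $k\le5$. Indeed, we then find $w_+$ orthogonal to the $u_j$ with $w_+\cdot w_+=1$. It is independent of the $u_j$ at every complex point, so we find $w_-$ orthogonal to the $u_j$ and to $w_+$ with $w_-\cdot w_-=-1$. Then $w=\frac{f+1}2w_++\frac{f-1}2w_-$ works for any $f$.

So let $f=\pm1$, and let $L$ be the module of vectors orthogonal to the $u_j$. It is the kernel of a split surjection $B^{2q}\to B^k$, so its formation commutes with base change. Note that
$$w\cdot w=f(1-a),\quad w_1=\varphi_M(a)w\quad\Longrightarrow\quad w_1\cdot w_1\equiv f\pmod{a^{M+1}}.\tag{3}$$
We argue by induction on $\dim B$, the zero ring being trivial. By (3) with $a$ nilpotent, we may assume $B$ reduced.

Over a field, a subspace of codimension $k$ in a sum of $q$ hyperbolic planes contains a sum of $q-k$ hyperbolic planes, and here $q-k\ge d+2$. Apply this and corollary 1 at the minimal primes of $B$, and clear denominators. We get a non-zero-divisor $D$ and vectors $e_j,e_j'\in L$, $0\le j\le d+1$, with
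$$e_j\cdot e_l=e_j'\cdot e_l'=0,\qquad e_j\cdot e_l'=D\,\delta_{jl}.$$
By induction there is $w\in L$ with $w\cdot w\equiv f\pmod D$.

On the complex points where $D\ne0$, consider the map $(e_j\cdot w/D^2)_{0\le j\le d}$ to $\mathbb C^{d+1}$. Its image is not Zariski dense, so it misses a real point $(c_j)$. Replace $w$ by $w-D\sum_{j\le d}c_je_j'$. The congruence is preserved, and now $e_0\cdot w,\dots,e_d\cdot w$ have no common zero outside $D=0$.

By the Nullstellensatz, some $B$-linear combination $p$ of $e_0,\dots,e_d$ satisfies $p\cdot w=D^n$ for some $n$. The vectors
$$y=D^ne_{d+1}-(e_{d+1}\cdot w)\,p,\qquad y'=D^ne'_{d+1}-(e'_{d+1}\cdot w)\,p$$
lie in $L$, are isotropic and orthogonal to $w$, and satisfy $y\cdot y'=D^{2n+1}$. By (3), a multiple $w_1$ of $w$ satisfies $f-w_1\cdot w_1=2bD^{2n+1}$ with $b\in B$. Then $w_1+y+by'$ is the required vector. $\square$

In what follows $A$ is the ring of polynomial functions on $X$. It is reduced, has dimension $d$, and its set of real points is $X$. The trick of bounding a denominator by means of itself, in the next proof, comes from Berr and Wörmann [2].

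**Lemma 5.** *Every positive $f\in A$ is a sum of $r$ squares in $A$.*

**Proof.** Take $\varepsilon$ such that $f_1=f-\varepsilon(1+f^2)$ is positive, and let $E$ be as in lemma 3. That lemma gives a positive $E_1$ such that $E_1^2f_1$ is a sum of $\kappa$ squares. By lemma 4 for $A/(EE_1)$ with $k=0$, there is a sum $a$ of $2q$ squares in $A$ such that $EE_1$ divides $1+a$. In particular $(1+a)^2f_1$ is a sum of $\kappa$ squares.

Take $C>\max_X a$ and apply lemma 3 to $C^2-a^2$. Since $E$ divides $1+a$, for large $n$ the polynomial
$$\psi(t)=(1+t)^{2n}\big(1+(C^2-t^2)^2\big)^{2n}(C^2-t^2)$$
is such that $\psi(a)$ is a sum of $\kappa$ squares. The set $\{\psi\ge0\}$ is compact and meets $\{t\ge0\}$ in $[0,C]$. So by Putinar's theorem, if $\alpha\in\mathbb R[t]$ is $>0$ on $[0,C]$, then $\alpha(a)$ is a sum of $2+2q+\kappa\le3\kappa+2$ squares.

Choose $p\in\mathbb R[t]$ such that $W=(1+t)^2p^2$ is so close to 1 on $[0,C]$ that $W_\pm>0$ there. Substituting $t=a$ in (1) writes $f$ as a sum of $\kappa+2(3\kappa+2)=r$ squares. $\square$

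**Lemma 6.** *Let $n\ge1500(d+1)$, and let $u_1,\dots,u_k\in A^n$, $1\le k\le4$, be linearly independent at every complex point. Then every positive $f\in A$ equals $w\cdot w$ for some $w\in A^n$ orthogonal to the $u_j$.*

**Proof.** We have $2q+5r\le1184d+1500\le n$. Split the coordinates into three blocks: the first $2q$, the last $r$, and a middle block of at least $4r$.

As the complex point varies, the spans of the $u_j$ sweep out a cone of dimension at most $d+k\le2q$. The complexification of a general real subspace of codimension $2q$ meets this cone only at 0. So after a constant rotation we may assume that the first blocks of the $u_j$ are independent at every complex point.

Let $R$ be the ring of quotients of elements of $A$ by positive elements, and let $U$ be the matrix with columns $u_j$. The matrix $U^TU$ is positive definite on $X$, so the Gram–Schmidt process diagonalizes it over $R$. By lemma 5 there is an $n\times k$ matrix $U'$ over $R$, with zero rows outside the middle block, such that $U'^TU'=U^TU$.

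Put $Y=U-U'$ and $M=Y^TU$. Then $M+M^T=Y^TY$, and this is positive definite on $X$ because $Y$ has the same first block as $U$. Hence $M$ is invertible over $R$, and the generalized reflection
$$S=I-YM^{-1}Y^T$$
satisfies $S^TS=I$ and $SU=U'$.

Let $F$ consist of the last $r$ columns of $S^T$. Then $F^TF=I$ and $F^TU=0$. Let $L$ be the module of vectors of $A^n$ that are supported in the first block and orthogonal to the $u_j$. For $w_0\in L$ we have $Y^Tw_0=0$, so $Sw_0=w_0$ and $F^Tw_0=0$.

Choose a positive $D\in A$ such that $DF$ has entries in $A$. Lemma 4 for $A/(D^2)$ gives $w_0\in L$ with $w_0\cdot w_0\equiv f\pmod{D^2}$; the lift to $L$ exists because $L$ is the kernel of a split surjection. Multiply $w_0$ by $1-D^2b$, with $b\in A$ uniformly close to $D^{-2}$. This preserves the congruence and makes $w_0\cdot w_0<f$ on $X$.

Thus $f-w_0\cdot w_0=D^2g$ with $g\in A$ positive. By lemma 5, $g=z\cdot z$ with $z\in A^r$. The vector $w=w_0+DFz$ has the required properties. $\square$

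We can now prove theorem 1.

For (a), let $\phi:X\to S^{N-1}$ be continuous. Choose a polynomial map $u:X\to\mathbb R^N$ uniformly close to $\phi$, with $u\cdot u<1$ on $X$. As $N>d$, after adding a small general constant vector $u$ has no complex zero. Lemma 6 gives $w$ orthogonal to $u$ with $w\cdot w=1-u\cdot u$. Then $w$ is uniformly small, and $u+w$ is a polynomial map into $S^{N-1}$ close to $\phi$.

For (b) and (c) we use the following assertion.

($*$) *If $n\ge N$ and $v:X\to\mathbb F^n$ is a polynomial unit vector, there is a polynomial map $h:X\to G_n$, homotopic to the constant map $I$, such that $hv$ is any prescribed constant unit vector.*

If $\mathbb F=\mathbb R$, then $v$ and a general constant unit vector $e$ are independent at every complex point, because $d+1<n$.

If $\mathbb F=\mathbb C$, regard $\mathbb C^n$ as $\mathbb R^{2n}$ with complex structure $J$. The orthonormal vectors $v,Jv$ span a $J$-stable plane at each complex point. If this plane meets the span of $e,Je$ nontrivially, it contains one of $e\pm iJe$. The planes sweep out a set of dimension at most $d+2$. As $e$ runs through $\mathbb R^{2n}$, the vectors $e\pm iJe$ fill the eigenspaces of $J$, of dimension $n>d+2$. So for a general unit vector $e$, the vectors $v,Jv,e,Je$ are independent at every complex point.

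In both cases lemma 6 gives a polynomial unit vector $w$ that is orthogonal over $\mathbb F$ to $v$ and $e$. For each $\theta$, the map
$$I+(\cos\theta-1)(vv^*+ww^*)+\sin\theta\,(wv^*-vw^*)$$
is polynomial with values in $G_n$. It equals $I$ for $\theta=0$ and sends $v$ to $w$ for $\theta=\pi/2$. Send $w$ to $e$ in the same way, and $e$ to the prescribed vector by a constant element of the connected group $G_n$. This proves ($*$).

Applying ($*$) to $v_1,\dots,v_j$ in turn, each time in the complement of the basis vectors already obtained, gives a polynomial map into $G_{N+j}$ that sends them to the first $j$ basis vectors. Its conjugate transpose proves (b).

In (c) the condition is necessary, since uniformly close maps are homotopic. Conversely, suppose that $\phi:X\to G_N$ is homotopic in $G_{N'}$ to a polynomial map. Applying ($*$) repeatedly to the last column, we deform this polynomial map to a polynomial map $g:X\to G_N$. The inclusion $G_N\subset G_{N'}$ is $(N-1)$-connected and $X$ is a polyhedron of dimension $d<N-1$. Hence $\phi$ and $g$ are homotopic in $G_N$, and $g^{-1}\phi$ is a finite product of continuous maps as close to $I$ as we wish. It remains to approximate these factors.

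For this we use products of reflections, as in [10]. For a unit vector $v\in\mathbb F^N$ put $\rho_v=I-2vv^*$. As the unit vector $e$ varies, the images of the differentials of $v\mapsto\rho_v\rho_e$ at $v=e$ span a nonzero invariant subspace of the Lie algebra of $G_N$. This Lie algebra is simple, so they span all of it. Therefore, for suitable $e_1,\dots,e_l$, the map
$$(v_1,\dots,v_l)\mapsto\rho_{v_1}\rho_{e_1}\cdots\rho_{v_l}\rho_{e_l}\in G_N$$
is a submersion at $(e_1,\dots,e_l)$. So every continuous map close enough to $I$ has this form, with continuous unit vectors $v_j$ on $X$. Approximating the $v_j$ by (a) proves the equivalence in (c).

Finally let $X=S^d$; the case $d=0$ is trivial. By [1], each element of $\pi_d(O)$ or $\pi_d(U)$ is represented by Clifford multiplication, which is a linear map on $\mathbb R^{d+1}$. Multiplying its first column by the conjugate of its determinant gives a polynomial map into some $G_{N'}$. This operation is a retraction onto $G_{N'}$, so every stable class of maps $S^d\to G_{N'}$ is obtained. The condition in (c) therefore always holds. $\square$
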